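# Cuspidal theta representations exist in every rank

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine all pairs $(r,\chi)$ for which the $n$-fold metaplectic cover of $GL_r$ over a number field has a cuspidal theta representation attached to the Hecke character $\chi$. This solves the existence problem posed by Friedberg and Ginzburg, who record examples only for $r\le 3$. It follows that, for every $n$, the $n$-fold cover of $GL_n$ has cuspidal representations with a unique Whittaker model at every place.

## 1. Introduction

Let $F$ be a number field containing the group $\mu_n$ of all $n$-th roots of unity, and let $\mathbb A$ be its adele ring. Let $\widetilde{GL}_r(\mathbb A)$ be the $n$-fold Kazhdan–Patterson cover with twisting parameter $c=0$, and let $\chi$ be a Hecke character. Put $\rho_j=\frac{r+1}{2}-j$.

A genuine irreducible automorphic representation is a *theta representation attached to $\chi$* if, at almost every place $v$, its Satake parameter (§2.2) is
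$$x_v=\chi_v(\varpi_v)\,\bigl(q_v^{\rho_1},\dots,q_v^{\rho_r}\bigr).$$
This is the parameter of the character $\chi_v\circ\det$ of $GL_r(F_v)$. Friedberg and Ginzburg [FG, §1] pose as "the basic problem" the question of deciding for which $n$, $r$ and $\chi$ a *cuspidal* theta representation exists. (They interchange the letters $n$ and $r$.)

### Previous results

Kazhdan and Patterson [KP1] constructed theta representations as residues of Eisenstein series when $\chi$ is an $n$-th power. These are not cuspidal.

Cuspidal examples are due to Gelbart and Piatetski-Shapiro [GP] for $r=n=2$, to Flicker [F1] for $r=2$, and to Patterson and Piatetski-Shapiro [PP] for $r=n=3$. For $r=n$ these examples have unique Whittaker models. They raise the question whether such cusp forms exist for every $n$. The case $n=4$ is studied in [Wg].

In general rank, the following necessary conditions are known. The paper [FG] leaves sufficiency open and states that no further examples are known.

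**Theorem FG** [FG, Theorem 1]. *For given $n$ and $\chi$ there is at most one $r\ge2$ for which a cuspidal theta representation attached to $\chi$ exists. If there is one, then $r\mid n$ and $\chi$ is not an $n$-th power.*

The known trace formula comparisons do not settle the problem. The global correspondence of Flicker and Kazhdan [FK] assumes conditions, such as supercuspidality, on components at finite places. It can therefore bear only on characters with special local behaviour. Mezo's comparison [Me] makes a coprimality assumption on $n$ that excludes $r\mid n$.

### New results

The case $n=2$ is classical, so **we assume $n\ge3$**. Then $F$ is totally complex. Define
$$
r_v(\chi)=\begin{cases}
\text{the order of }\chi_v|_{\mu_n} & v\text{ finite},\\
1 & v\text{ complex and }\chi_v|_{\mu_n}=1,\\
n & v\text{ complex and }\chi_v|_{\mu_n}\ne1,
\end{cases}
\qquad r(\chi)=\operatorname{lcm}_v\, r_v(\chi).
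$$

**Theorem A.** *Let $r\ge2$. The group $\widetilde{GL}_r(\mathbb A)$ has a cuspidal theta representation attached to $\chi$ if and only if $r=r(\chi)$. In particular, it has one for some $\chi$ if and only if $r\mid n$.*

We prove existence for $r=r(\chi)$. The converse then follows from Theorem FG.

**Theorem B.** *Let $r=n$, and let $\pi$ be a cuspidal theta representation. Then every local component of $\pi$, including those at places dividing $n$, has a one-dimensional space of Whittaker functionals. Hence, for every $n$ and every $F\supset\mu_n$, there are genuine cusp forms on $\widetilde{GL}_n(\mathbb A)$ whose Whittaker functions are Euler products.*

No finite place with $r_v(\chi)=r$ is required in Theorem A. The complex places also affect the rank in a way that the finite places do not. For example, let $n=4$ and suppose that $\chi$ has order two on $\prod_v\mu_n$. The cuspidal theta representation lives on $GL_2$ if $\chi_v|_{\mu_4}$ is trivial at all complex places, and on $GL_4$ otherwise.

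### Method

Gao and Weissman [GW] use the fact that a tame cover of a parahoric subgroup comes from a *linear* reductive group over the residue field, and they compute its coroots. They apply this at vertices of the building to count Whittaker functionals.

We apply it to the walls crossed by a gallery (§3). This gives a spectral gap between the parameter $x_v$ and every representation unitarily induced from a proper Levi subgroup. High powers of a Hecke operator then remove the continuous spectrum, so no supercuspidal test function is needed (§4). Comparing elliptic terms with those of $GL_r$ produces a square-integrable theta representation (§5). The same local bound, together with central characters, forces it to be cuspidal (§6).

## 2. Notation and quoted results

### 2.1. The cover

Let $G=GL_r$, with diagonal torus $T$ and upper triangular Borel subgroup $B=TU$. Fix an embedding $\mu_n\subset\mathbb C^\times$. Representations of covers are genuine, and test functions are antigenuine. We use the following facts from [KP1, §0].

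The cover splits canonically over unipotent subgroups and over $G(\mathbb C)$. It has standard splittings over $G(F)$ and over $K_v=G(\mathcal O_v)$ for finite $v\nmid n$. We regard all these groups as subgroups of the cover.

There is a section $s$ over $T$, compatible with these splittings, such that
$$s(t)s(t')=s(tt')\prod_{i<j}(t_i,t'_j),$$
where $(\,,)$ is the $n$-th Hilbert symbol. Thus $t\mapsto s(t^n)$ is a homomorphism. If $t$ is central in a standard Levi subgroup $M$, then $s(t^n)$ is central in $\tilde M$.

If $E\subset M_r(F_v)$ is an étale subalgebra of degree $r$ and $x,y\in E^\times$, the commutator of their lifts is
$$[x,y]=(\det x,\det y)_{F_v}\,(x,y)_E^{-1}.\tag{2.1}$$

### 2.2. Satake parameters

Let $v\nmid n$ be finite, and put $\varpi_j=s(\operatorname{diag}(1,\dots,\varpi_v^n,\dots,1))$, with $\varpi_v^n$ in position $j$.

An irreducible unramified representation $\tau$ of $\tilde M_v$ embeds in a normalized principal series $\operatorname{Ind}\xi$, where $\xi$ is an irreducible unramified representation of $\tilde T_v$. The scalars $t_j=\xi(\varpi_j)$ form the *parameter* $t(\tau)$. It is defined up to the Weyl group of $M$ and is compatible with parabolic induction. If $\tau$ is unitary, then $\overline{t(\tau)}^{\,-1}$ is Weyl-conjugate to $t(\tau)$. As in [FG], the parameter records the inducing character on $n$-th powers.

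Consider the spherical Hecke functions on $\tilde G_v$ supported where $n\mid\operatorname{val}\det$. The Satake transform identifies their algebra with $\mathbb C[t_1^{\pm1},\dots,t_r^{\pm1}]^{S_r}$; see [KP2], [FK]. For a symmetric Laurent polynomial $h$, let $\tilde h$ be the corresponding function. It acts on the spherical vector of $\tau$ by $h(t(\tau))$. Let $h'$ be the spherical function on $G(F_v)$ with Satake transform $h$.

### 2.3. The fundamental lemma

Let $D$ be the Weyl discriminant, and let $G_v^\circ$ be the set of $\delta\in G(F_v)$ such that $\delta^n$ is regular semisimple. The papers [KP2] and [FK] define a continuous, conjugation-equivariant map
$$G_v^\circ\to\tilde G_v,\qquad \delta\mapsto\delta^*=u_v(\delta)\,\tilde\delta^{\,n}.$$
Here $\tilde\delta$ is any lift of $\delta$. The sign $u_v(\delta)$ is built from quadratic Hilbert symbols, and is trivial if $n$ is odd or $v$ is complex. The map satisfies
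$$(\zeta\delta)^*=\delta^*\quad(\zeta\in\mu_n\text{ a scalar matrix}),\qquad \prod_vu_v(\delta)=1\quad(\delta\text{ rational}).\tag{2.2}$$

Test functions $f$ on $\tilde G_v$ and $f'$ on $G(F_v)$ *match* if
$$|D(\delta^n)|^{1/2}\,O_{\delta^*}(f)=|D(\delta)|^{1/2}\,O_\delta(f')\qquad(\delta\in G_v^\circ).$$
Both orbital integrals use the same measure on the quotient of $G(F_v)$ by the centralizer of $\delta$.

**Theorem 2.1** (Kazhdan–Patterson, Flicker–Kazhdan, Waldspurger). *For all but finitely many $v$, the functions $\tilde h$ and $h'$ match for every $h$.*

This is the spherical matching of [KP2] and [FK]. It rests on the fundamental lemma for automorphic induction, proved in [Wa]; see the appendix to [F2]. We state it without central characters. For diagonal $\delta$ it is the definition of the Satake transforms, which fixes the normalization.

### 2.4. Spectral theory

Let $A=\mathbb R_{>0}$, embedded diagonally in the archimedean centre. Let $L^2$ be the genuine part of $L^2(G(F)A\backslash\tilde G(\mathbb A))$, with right regular representation $R$. We use three facts, which also hold for $G$ itself.

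**(S1)** We have $L^2=L^2_{\rm disc}\oplus L^2_{\rm cont}$. The second summand is a direct integral of representations unitarily induced from irreducible unitary representations of proper Levi subgroups [MW, Chapter VI].

**(S2)** An irreducible subspace of $L^2_{\rm disc}$ that is not cuspidal is a subquotient of a representation induced from an irreducible cuspidal automorphic representation of a proper Levi subgroup [MW, I.3 and V.3]. The book [MW] treats finite central covers throughout.

**(S3)** For a smooth compactly supported $f$, the operator $R(f)$ is of trace class on $L^2_{\rm disc}$.

Fact (S3) follows from the trace class theorem for arithmetic groups [Ji], [Mü]. Indeed, the cover splits at infinity. At a fixed finite level, $L^2$ therefore embeds in a finite sum of spaces $L^2(\Gamma A\backslash G(F_\infty))$. Each $\Gamma$ is the kernel of a $\mu_n$-valued character of a congruence subgroup, so it is arithmetic.

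## 3. A spectral gap from residual extensions

Fix a finite place $v\nmid n$, with residue field $\mathbb F_q$, and a standard Levi subgroup $M$. Our cover is a Brylinski–Deligne cover with $Q(\alpha^\vee)=-1$ [GW, §4.1]. We use the following result.

**Theorem 3.1** [GW, §1.4 and Theorem 1.2]. *Let $x$ be a point of the standard apartment. The full tame extension of the parahoric subgroup at $x$ is pulled back from the $\mathbb F_q$-points of a connected reductive group $\bar M'_x$. This group is a central extension of the reductive quotient by $\mathbb G_m$. The hyperspecial splitting identifies its cocharacter lattice with $X_*(T)\oplus\mathbb Z$, and its coroots are*
$$\bigl(\alpha^\vee,\ \alpha(x)Q(\alpha^\vee)\bigr),\qquad \alpha(x)\in\mathbb Z.$$

In a genuine representation of the $n$-fold cover, the central $\mathbb F_q^\times$ acts through a fixed character $\epsilon'$ of order $n$.

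For an alcove $C$ in the apartment of $M$, write its Iwahori subgroup as $I_C=T(\mathcal O_v)I_C^+$. Lift it to the cover using $s$ on $T(\mathcal O_v)$ and the unique splitting of the pro-$p$ group $I_C^+$. In a unitary representation of $\tilde M_v$, let $e_C$ be the orthogonal projection onto the $I_C$-fixed vectors.

**Lemma 3.2.** *If $C$ and $C'$ are adjacent across the wall $\alpha=l$, and $n\nmid l$, then $\|e_Ce_{C'}\|\le q^{-1/2}$.*

*Proof.* Take $x$ in the interior of the common facet. Both projections factor through the vectors fixed by the pro-unipotent radical at $x$. These vectors form a representation of $\bar M'_x(\mathbb F_q)$, a group of semisimple rank one.

On this space, $e_C$ and $e_{C'}$ project onto the $\theta$-eigenspaces of two opposite Borel subgroups. Here $\theta$ is the character $1\otimes\epsilon'$ of $T(\mathbb F_q)\times\mathbb F_q^\times$. Let $\beta^\vee$ be the coroot that is positive for the first Borel subgroup. By Theorem 3.1, $\theta\circ\beta^\vee=(\epsilon')^{\pm l}$, which is nontrivial.

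Let $u_\pm$ parametrize the two root subgroups. For $y\ne0$ we have
$$u_-(y)=u_+(y^{-1})\,\beta^\vee(y^{-1})\,\dot w\,u_+(y^{-1})$$
with a fixed Weyl representative $\dot w$. Hence
$$
e_Ce_{C'}e_C=\frac1q\sum_{y\in\mathbb F_q}e_C\,u_-(y)\,e_C
=\frac1q e_C+\frac1q\Bigl(\sum_{y\ne0}\theta(\beta^\vee(y^{-1}))\Bigr)e_C\dot we_C=\frac1q e_C.
$$
Since $\|e_Ce_{C'}\|^2=\|e_Ce_{C'}e_C\|$, the lemma follows. ∎

**Proposition 3.3.** *Let $\tau$ be an irreducible unitary unramified representation of $\tilde M_v$. If $j$ lies in a block of $M$ of size $k$, then*
$$q^{-(k-1)/2}\le|t_j(\tau)|\le q^{(k-1)/2}.$$

*Proof.* By Hermitian symmetry it suffices to prove the upper bound.

Embed $\tau$ in $\operatorname{Ind}\xi$. Suppose that $|t_j|<|t_{j+1}|$ for two adjacent indices of a block. The corresponding intertwining integral converges. By the Gindikin–Karpelevich formula [KP1, §I.2], it multiplies the spherical vector by
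$$\frac{1-q^{-1}t_j/t_{j+1}}{1-t_j/t_{j+1}}\ne0.$$
So $\tau$ also embeds in a principal series with these two entries exchanged. We may therefore assume that the first index $j$ of our block has the largest $|t_j|$ in that block.

Let $C_0$ be the standard alcove. For $\phi\in\tau^{I_{C_0}}$, the Iwahori factorization shows that $e_{C_0}\tau(\varpi_j)\phi$ is the average of $\tau(\varpi_j)\phi$ over $(U\cap M)(\mathcal O_v)$. Evaluating at $1$ in the induced model gives
$$\bigl(e_{C_0}\tau(\varpi_j)\phi\bigr)(1)=q^{-n(k-1)/2}\,t_j\,\phi(1).$$
Evaluation at $1$ is nonzero on the spherical vector. Thus $q^{-n(k-1)/2}t_j$ is an eigenvalue of $e_{C_0}\tau(\varpi_j)e_{C_0}$ on the finite-dimensional space $\tau^{I_{C_0}}$.

Choose a minimal gallery $C_0,\dots,C_L=\varpi_jC_0$. Since $\varpi_j$ centralizes $\tilde T_v$, we have $\tau(\varpi_j)e_{C_0}=e_{C_L}\tau(\varpi_j)$. Minimality gives
$$I_{C_i}=(I_{C_i}\cap I_{C_0})(I_{C_i}\cap I_{C_{i+1}}),$$
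compatibly with the lifts. Hence $e_{C_0}e_{C_i}e_{C_{i+1}}=e_{C_0}e_{C_{i+1}}$, and by induction
$$e_{C_0}e_{C_L}=e_{C_0}e_{C_1}\cdots e_{C_L}.$$

There are $k-1$ positive roots of $M$ involving the index $j$. For each of them the gallery crosses $n$ walls with consecutive levels, and $n-1$ of these levels are not divisible by $n$. Lemma 3.2 gives
$$q^{-n(k-1)/2}|t_j|\le\|e_{C_0}e_{C_L}\|\le q^{-(n-1)(k-1)/2}.\qquad∎$$

The same proof with $n=1$ applies to the linear group. The bound could also be extracted from the Hecke algebra isomorphisms of [FK] and [Sa].

The parameter $x_v$ of a unitary $\chi$ has an entry of absolute value $q^{(r-1)/2}$. By Proposition 3.3, parameters of unitary representations of proper Levi subgroups have all entries of absolute value at most $q^{(r-2)/2}$. This is the gap we need.

## 4. A limit trace formula

Twisting a representation by $|\det|^{z/n}$ replaces $\chi$ by $\chi|\cdot|^z$, and this does not change $r(\chi)$. We may therefore assume that $\chi$ is unitary and trivial on $A$.

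Fix a finite set $S$ of places containing:

* the archimedean places and the divisors of $n$;
* the places where $\chi$ ramifies and those excluded in Theorem 2.1;
* a nonempty set of finite places generating the ideal class group.

Put $K^S=\prod_{v\notin S}K_v$. Let $V$ be the closed span of the spaces $\pi^{K^S}$, where $\pi\subset L^2_{\rm disc}$ is irreducible and $t(\pi_v)=x_v$ for all $v\notin S$. For a nonempty finite set $\Sigma$ of places outside $S$, define $V_\Sigma$ in the same way, imposing $t(\pi_v)=x_v$ only for $v\in\Sigma$.

Let $c_1,\dots,c_r$ be the elementary symmetric polynomials, and put
$$
h_\Sigma=1-\varepsilon\sum_{v\in\Sigma}\sum_{i=1}^r\bigl(c_i(t_v)-c_i(x_v)\bigr)\bigl(c_i(t_v^{-1})-c_i(x_v^{-1})\bigr).
$$
On parameters of unitary representations this equals $1-\varepsilon\sum|c_i(t_v)-c_i(x_v)|^2$. Such parameters are bounded. We fix $\varepsilon>0$ so small that these values lie in $[0,1]$, both for $\tilde G$ and for $G$.

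For a test function $f$ on $\tilde G(\mathbb A)$, put $X=G(F)A\backslash G(\mathbb A)$ and
$$K_f(x,y)=\sum_{\gamma\in G(F)}\int_Af(x^{-1}a\gamma y)\,da,\qquad J(f)=\int_XK_f(x,x)\,dx.$$
All unspecified local components of test functions are unit elements.

**Proposition 4.1.** *Let $f_S=\bigotimes_{v\in S}f_v$, where some finite component is supported on elliptic regular elements. Put $f_N=f_S\otimes\tilde h_\Sigma^{\,N}$, using convolution powers. Then*
$$\lim_{N\to\infty}J(f_N)=\operatorname{tr}\bigl(R(f_S)\mid V_\Sigma\bigr).$$
*The same statement holds for $G$.*

*Proof.* Let $H$ be the operator on $L^2$ given by $\tilde h_\Sigma$ and by the unit elements at the other places outside $S$. It satisfies $0\le H\le1$. Let $P_d$ and $P_c$ be the projections onto the discrete and continuous spectra.

*Step 1: the gap.* By (S1) and Proposition 3.3, the parameters at $v\in\Sigma$ occurring in $L^2_{\rm cont}$ lie in a compact set that does not meet the Weyl orbit of $x_v$. Hence
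$$\eta:=\|HP_c\|<1.$$
It follows that $H^N$ converges strongly to the projection $P_\Sigma$ onto $V_\Sigma$.

*Step 2: the support of the kernel.* Fix a Siegel set mapping onto $X$. Its elements have the form $x=b\omega$. Here $\omega$ lies in a fixed compact set, and $b=\operatorname{diag}(b_1,\dots,b_r)$ has positive real entries with $\prod b_i=1$ and $b_i/b_{i+1}\gg1$.

Suppose that $x^{-1}a\gamma x$ lies in the support of $f_N$. At places in $\Sigma$, the entries of this matrix and of its inverse are at most $e^{O(N)}$. Its remaining components lie in a fixed compact set. Taking determinants gives $|a|_{\mathbb A}\ge e^{-O(N)}$.

The characteristic polynomial of $\gamma$ is irreducible. So for each $i<r$ there is a nonzero entry $\gamma_{jl}$ with $l\le i<j$. By the product formula, the $(j,l)$ entry of $b^{-1}a\gamma b$ has idelic norm $|ab_l/b_j|_{\mathbb A}$, and this norm is at most $e^{O(N)}$. Since $b_i/b_{i+1}\ll b_l/b_j$, we obtain
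$$b_i/b_{i+1}\le e^{cN}\qquad(1\le i<r)\tag{4.1}$$
with $c$ independent of $N\ge1$.

Let $X_N\subset X$ be the image of the part of the Siegel set satisfying (4.1), and let $1_N$ be multiplication by its characteristic function. Then $K_{f_N}(x,x)$ is supported in $X_N$. The same argument applies to $|f_N|$, so the sum and integrals defining $J(f_N)$ converge absolutely.

*Step 3: a Hilbert–Schmidt bound.* For a fixed test function $g$, the value $|K_g(x,x)|$ is at most a constant times the number of $\gamma\in G(F)$ with $b^{-1}\gamma b$ in a fixed compact set. The entries $\gamma_{jl}$ of such a matrix lie in a fixed fractional ideal and have archimedean size $O(b_j/b_l)$. Hence
$$|K_g(x,x)|\ll\prod_{j,l}\max(1,b_j/b_l)^{[F:\mathbb Q]}\ll\delta_B(b).$$
In Iwasawa coordinates the invariant measure has density $\delta_B(b)^{-1}$. Applying the estimate to $g*g^*$ gives
$$\|1_NR(g)\|_{\rm HS}^2=\int_{X_N}K_{g*g^*}(x,x)\,dx\ll_g N^{r-1}.\tag{4.2}$$

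*Step 4: the limit.* By the Dixmier–Malliavin theorem [DM], $f_S$ is a finite sum $\sum_m g_m*g'_m$ of convolutions of test functions. By Steps 2 and 3,
$$J(f_N)=\sum_m\operatorname{tr}\bigl(1_NR(g_m)\,H^N\,R(g'_m)1_N\bigr).$$
Write $H^N=H^NP_c+H^NP_d$. By Step 1 and (4.2), the continuous part is $O(\eta^NN^{r-1})$, which tends to zero.

The discrete part is $\operatorname{tr}(1_NH^N\cdot P_dR(f_S))$. The operator $P_dR(f_S)$ is of trace class by (S3), and the contractions $1_NH^N$ converge strongly to $P_\Sigma$. So this part converges to $\operatorname{tr}(P_\Sigma R(f_S))$. ∎

## 5. A square-integrable theta representation

In this section we assume that $r=r(\chi)\ge2$. In particular $r\mid n$.

**Lemma 5.1.** *For finite $v\in S$ there are matching functions $f_v,f'_v$ such that*
$$\int_{G(F_v)}f'_v(g)\chi_v(\det g)\,dg\ne0.$$
*The support of $f_v$ lies over elliptic regular $n$-th powers. Every $\delta$ in the support of $f'_v$ has $\delta^n$ elliptic regular.*

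*Proof.* Choose $\delta_0$ with $\delta_0^n$ elliptic regular. The $n$-th power map is a local homeomorphism at $\delta_0$. Choose a compact open neighbourhood $\Omega$ of $\delta_0$ that it maps homeomorphically onto an open set $\Omega'$ of elliptic regular elements. Take $\Omega$ so small that $\chi_v\circ\det$ is constant on it.

An $n$-th root of $\gamma\in\Omega'$ commutes with $\gamma$, so it lies in the field $F_v[\gamma]$. The full inverse image of $\Omega'$ is therefore $\mu_n\Omega$.

Let $f_v$ be the antigenuine function supported over $\Omega'$ with $f_v(\delta^*)=1$ for $\delta\in\Omega$. Put $f'_v(\delta)=|D(\delta^n)/D(\delta)|^{1/2}$ on $\mu_n\Omega$, and $f'_v=0$ elsewhere. By (2.2),
$$|D(\delta)|^{1/2}f'_v(\delta)=|D(\delta^n)|^{1/2}f_v(\delta^*)\qquad(\delta\in G_v^\circ),$$
so the functions match.

Since $r_v(\chi)\mid r$, we have $\chi_v(\zeta^r)=1$ for $\zeta\in\mu_n$. Thus $\chi_v\circ\det$ is constant on $\mu_n\Omega$, where $f'_v$ is positive. ∎

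Now let $v$ be complex. Write $\chi_v(z)=z^\kappa\bar z^{\kappa'}$, with $\kappa-\kappa'\in\mathbb Z$ and $\operatorname{Re}(\kappa+\kappa')=0$. Let $d\in\{0,\dots,n-1\}$ be the residue of $\kappa-\kappa'$ modulo $n$. By the definition of $r(\chi)$, either $d=0$ or $r=n$.

In both cases there is a unique $w\in S_r$ with $w(j)\equiv j-d\pmod n$ for all $j$. Let $\Theta_v$ be the principal series of $GL_r(\mathbb C)$ induced from the characters
$$\lambda_j(z)=z^{(\kappa+\rho_j)/n}\,\bar z^{(\kappa'+\rho_{w(j)})/n},\qquad 1\le j\le r.\tag{5.1}$$
The two exponents differ by an integer, so these characters are well defined.

**Lemma 5.2.** *The representation $\Theta_v$ is irreducible and unitarizable. There is a constant $C_v\neq0$ with the following property. Every test function $f_v$ that is finite under the maximal compact subgroup has a matching $f'_v$, and*
$$\int_{G(\mathbb C)}f'_v(g)\chi_v(\det g)\,dg=C_v\operatorname{tr}\Theta_v(f_v).$$

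*Proof.* For $i\ne j$, the difference $(\rho_i-\rho_j)/n$ of holomorphic exponents is not an integer. So $\Theta_v$ is irreducible.

The permutation $w$ translates each of the blocks $\{1,\dots,d\}$ and $\{d+1,\dots,r\}$ onto its mirror image. On a block of size $k$, the characters (5.1) are therefore a single unitary character times
$$|\cdot|_{\mathbb C}^{y},\qquad y=\tfrac{k-1}{2n},\ \tfrac{k-3}{2n},\ \dots,\ -\tfrac{k-1}{2n}.$$
All these exponents satisfy $|y|<\frac12$. Pairing $y$ with $-y$ shows that $\Theta_v$ is induced from unitary characters and complementary series of $GL_2(\mathbb C)$. Hence it is unitarizable.

For a test function $f$, the function $\Phi_f(t)=|D(t)|^{1/2}O_t(f)$ extends smoothly to $T(\mathbb C)$. Its Fourier transform gives the traces of $f$ on the principal series. By the trace Paley–Wiener theorem [CD], the functions $\Phi_f$ with $f$ finite under the maximal compact subgroup are exactly the $S_r$-invariant elements of $C_c^\infty(T(\mathbb C))$ that are finite under the compact torus. This class is stable under pullback by $t\mapsto t^n$. So there is an $f'_v$ with $\Phi_{f'_v}(t)=\Phi_{f_v}(t^n)$, and it matches $f_v$.

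The Weyl denominator formula gives
$$|D(t)|_{\mathbb C}^{1/2}=\sum_{w_1,w_2\in S_r}\operatorname{sgn}(w_1w_2)\,t^{w_1\rho}\,\bar t^{\,w_2\rho}.$$
By Weyl integration and $S_r$-invariance, the integral in the lemma is a positive constant times
$$\sum_{w'\in S_r}\operatorname{sgn}(w')\int_{T(\mathbb C)}\Phi_{f_v}(t^n)\prod_jt_j^{\kappa+\rho_j}\,\bar t_j^{\,\kappa'+\rho_{w'(j)}}\,dt.$$
A term vanishes unless its character is trivial on $\mu_n^r$. This condition says that $d+w'(j)-j\equiv0\pmod n$ for all $j$, that is, $w'=w$. The remaining term is a nonzero constant times the Fourier transform of $\Phi_{f_v}$ at $(\lambda_j)_j$. ∎

Take $f_v,f'_v$ from Lemma 5.1 at the finite places of $S$, and from Lemma 5.2 at the complex places. Put $f'_N=f'_S\otimes(h'_\Sigma)^N$. Write $J'$, $R'$ and $V'$ for the analogues of $J$, $R$ and $V$ on $G$.

**Lemma 5.3.** *For every $N$ we have $J(f_N)=J'(f'_N)$.*

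*Proof.* Only elliptic regular $\gamma\in G(F)$ contribute to $J(f_N)$. Fix such a $\gamma$ whose class meets the support, and put $E=F[\gamma]$.

The element $\det\gamma$ is an $n$-th power at every place of $S$. Outside $S$ its valuations are divisible by $n$. So the abelian extension $F(\sqrt[n]{\det\gamma})/F$ is everywhere unramified and splits at $S$. Since $S$ generates the class group, this extension is trivial. Thus $\det\gamma\in F^{\times n}$.

The contribution of the class of $\gamma$ is
$$\int_{E^\times A\backslash G(\mathbb A)}\int_Af_N(x^{-1}a\gamma x)\,da\,dx.$$
Under left translation of $x$ by $y\in\mathbb A_E^\times$, the integrand transforms by the commutator character. By (2.1), this character is $y\mapsto(\gamma,y)_E^{\pm1}$. The contribution therefore vanishes unless $\gamma$ is an $n$-th power in every completion of $E$. As $\mu_n\subset E$, this forces $\gamma\in E^{\times n}$. Hence
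$$J(f_N)=\sum_{\{\gamma\}}\operatorname{vol}(E^\times A\backslash\mathbb A_E^\times)\int_AO_{a\gamma}(f_N)\,da,$$
where the sum runs over elliptic regular classes with $\gamma\in E^{\times n}$.

Likewise, $J'(f'_N)$ is the analogous sum over classes $\{\delta\}$ with $\delta^n$ elliptic regular. The map $\{\delta\}\mapsto\{\delta^n\}$ between these two sets of classes is exactly $n$-to-one. Indeed, $\gamma$ has $n$ roots in $E$, and an element conjugating one root to another centralizes $\gamma$, so it lies in $E$.

For $\delta^n=\gamma$, local matching, (2.2) and the product formula for the discriminants give
$$O_{a\delta}(f'_N)=O_{a^n\gamma}(f_N).$$
The substitution $a\mapsto a^n$ contributes a factor $1/n$, which cancels the number of roots. ∎

**Proposition 5.4.** *There is an irreducible $\pi\subset L^2_{\rm disc}$ with $t(\pi_v)=x_v$ for all $v\notin S$ and $\pi_v\simeq\Theta_v$ for all complex $v$.*

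*Proof.* Let $N\to\infty$ in Lemma 5.3 and apply Proposition 4.1 to both groups. Then let $\Sigma$ increase to the set of all places outside $S$. The projections $P_\Sigma$ decrease strongly to the projection onto $V$. By (S3),
$$\operatorname{tr}(R(f_S)\mid V)=\operatorname{tr}(R'(f'_S)\mid V').$$

Functions in $V'$ are invariant under $SL_r(F_v)$ for $v\notin S$. By strong approximation they factor through the determinant, so $V'=\mathbb C\cdot\chi\circ\det$. Lemmas 5.1 and 5.2 now give
$$\operatorname{tr}(R(f_S)\mid V)=C\prod_{v\mid\infty}\operatorname{tr}\Theta_v(f_v),\tag{5.2}$$
where $C\neq0$ is independent of the archimedean test functions.

As a function of these test functions, the left side is an absolutely convergent linear combination of irreducible unitary characters of $G(F_\infty)$. The right side is a nonzero multiple of one such character. By linear independence of unitary characters for absolutely convergent sums [LL, Lemma 6.1], the representation $\bigotimes_{v\mid\infty}\Theta_v$ occurs on the left. ∎

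## 6. Cuspidality and the proof of Theorem A

**Proposition 6.1.** *The representation $\pi$ of Proposition 5.4 is cuspidal.*

*Proof.* Suppose not. By (S2), $\pi$ is a subquotient of a representation induced from a cuspidal representation $\sigma$ of $\tilde M(\mathbb A)$, with $M\ne G$. For $v\notin S$, the component $\sigma_v$ is unramified, and its parameter is a permutation of $x_v$.

Fix $v_1\notin S$. The representation $\sigma$ becomes unitary after a twist by a positive character of $M(\mathbb A)$. Such a twist multiplies all parameter entries in a block by the same number. By Proposition 3.3, two entries in a block of size $k$ have ratio of absolute value at most $q_{v_1}^{k-1}$. The block therefore carries $k$ *consecutive* entries of $x_{v_1}$.

Consider the block carrying the largest entry, and let $k<r$ be its size. It carries the entries with exponents $\rho_1,\dots,\rho_k$.

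For $z\in\mathbb A^\times$, let $\iota(z)$ be the scalar $z$ in this block and the identity in the other blocks. The central element $s(\iota(z)^n)$ acts on $\sigma$ by a scalar $\omega(z)$. The function $\omega$ is a Hecke character. It is trivial on $\prod_v\mu_n$, because it depends only on $z^n$.

For each $v\notin S$, the character $\omega_v\chi_v^{-k}$ is unramified and positive. By weak approximation, $\omega\chi^{-k}$ is positive everywhere, so it equals $|\cdot|^y$ for a real number $y$. Evaluating at a uniformizer at $v_1$ gives
$$\omega=\chi^k|\cdot|^y,\qquad y=-(\rho_1+\dots+\rho_k)=\sum_{l\in L}\rho_l,\qquad L=\{r-k+1,\dots,r\}.\tag{6.1}$$
In particular, the order of $\chi_v|_{\mu_n}$ divides $k$ for every $v$. If these restrictions are trivial at all complex places, then $r=r(\chi)$ divides $k$. This is a contradiction.

Otherwise $r=n$, and some complex place $v$ has $d\ne0$. The representation $\sigma_v$ is a subquotient of a principal series of $M(\mathbb C)$, with inducing characters $z^{\nu_j}\bar z^{\nu'_j}$, where $\nu_j-\nu'_j\in\mathbb Z$. Compare infinitesimal characters with those of $\pi_v\simeq\Theta_v$. As $j$ runs over our block, we get
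$$\{n\nu_j\}=\{\kappa+\rho_l:l\in L_1\},\qquad\{n\nu'_j\}=\{\kappa'+\rho_l:l\in L_2\}$$
for two $k$-element subsets $L_1,L_2\subset\{1,\dots,n\}$.

By (6.1), $\omega_v(z)=z^{k\kappa+y}\bar z^{k\kappa'+y}$. So the sum of the $\rho_l$ over either subset is $y$. This is the smallest possible sum of $k$ distinct $\rho_l$, and it is attained only by $L$. Hence $L_1=L_2=L$.

The conditions $\nu_j-\nu'_j\in\mathbb Z$ now say that $L$ is stable under translation by $d$ in $\mathbb Z/n\mathbb Z$. But $L$ is a nonempty proper interval, so it has exactly one element whose predecessor is not in $L$. A translation preserving $L$ fixes that element. This forces $d=0$, a contradiction. ∎

**Proof of Theorem A.** If $r(\chi)\ge2$, Propositions 5.4 and 6.1 give a cuspidal theta representation in rank $r(\chi)$. By Theorem FG there is none in any other rank $r\ge2$.

If $r(\chi)=1$, then $\chi$ is trivial on $\prod_v\mu_n$. The image of this group is the whole $n$-torsion subgroup of $\mathbb A^\times/F^\times$, because an element of $F$ that is everywhere locally an $n$-th power is an $n$-th power. Thus $\chi$ factors through the $n$-th power map of the idele class group. That map is proper, so the resulting character of its image extends to a Hecke character $\chi_1$, and $\chi=\chi_1^n$. Theorem FG then excludes every $r\ge2$.

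Finally, $r(\chi)$ always divides $n$. Conversely, let $r\mid n$. Put a character of $\mu_n$ of order $r$ at one finite place, its inverse at another, and the trivial character elsewhere. This defines a character of the compact subgroup $(\prod_v\mu_n)/\mu_n$ of $\mathbb A^\times/F^\times$. Any extension $\chi$ of it has $r(\chi)=r$. ∎

## 7. Proof of Theorem B

We adapt the global argument that Kazhdan and Patterson use for residual theta representations [KP1, §II.2]. Let $\psi$ be a generic character of $U(F)\backslash U(\mathbb A)$, let $P$ be the mirabolic subgroup, and put
$$\ell(\phi)=\int_{U(F)\backslash U(\mathbb A)}\phi(u)\overline{\psi(u)}\,du.$$
For smooth $\phi\in\pi$, cuspidality gives the usual Fourier expansion
$$\phi(g)=\sum_{\gamma\in U(F)\backslash P(F)}\ell\bigl(\pi(\gamma g)\phi\bigr).\tag{7.1}$$
In particular $\ell\ne0$, so every local component of $\pi$ is generic.

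At almost every finite place, $\pi_v$ is an unramified exceptional representation. Since $r=n$, its Whittaker space is one-dimensional [KP1, Corollary I.3.6]. At complex places the cover splits, and continuous Whittaker functionals are unique up to scalars by [Sh].

Let $S_0$ be the finite set of remaining places, all of them finite. Write $\pi=\pi_{S_0}\otimes\pi^{S_0}$. Uniqueness outside $S_0$ gives a factorization $\ell=\ell_0\otimes\ell^0$. Let
$$\mathrm{pr}:\pi_{S_0}\longrightarrow\mathcal J=\bigotimes_{v\in S_0}(\pi_v)_{U,\psi}$$
be the projection to the twisted Jacquet module, and regard $\ell_0$ as a functional on $\mathcal J$. We must show that $\dim\mathcal J=1$.

The bottom step of the Bernstein–Zelevinsky filtration ([BZ, §5]; see [KP1, §I.5] for covers) is a $\tilde P_{S_0}$-embedding
$$\operatorname{ind}_{\mu_nU_{S_0}}^{\tilde P_{S_0}}(\psi)\otimes\mathcal J\hookrightarrow\pi_{S_0},\qquad \mathrm{pr}(\varphi\otimes y)=\varphi(1)\,y.$$
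Here the induction is compact and genuine.

Suppose that $\dim\mathcal J\ge2$. Choose $0\ne y\in\ker\ell_0$ and $\varphi\ne0$, and put $\xi_0=\varphi\otimes y\neq0$. Then
$$\ell_0\bigl(\mathrm{pr}(\pi(p)\xi_0)\bigr)=\varphi(p)\,\ell_0(y)=0\qquad(p\in\tilde P_{S_0}).$$

Take a nonzero smooth $\xi^0\in\pi^{S_0}$, and put $\phi=\xi_0\otimes\xi^0$. By (7.1), $\phi$ vanishes on $\tilde G(\mathbb A^{S_0})$, and hence on $G(F)\tilde G(\mathbb A^{S_0})$. This set is dense in $\tilde G(\mathbb A)$ by weak approximation. Thus $\phi=0$, a contradiction.

Therefore every local Whittaker space is one-dimensional, and $\ell$ is the product of the local functionals. Cuspidal theta representations with $r=n$ exist by Theorem A. ∎
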